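# Critical points of Ginzburg–Landau energies with anisotropic elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the limit $\varepsilon\to0$ for arbitrary critical points of $\int_\Omega[\frac12\mathbb A\nabla u:\nabla u+W(u)/\varepsilon^2]$ in a star-shaped planar domain. Here $\mathbb A$ is any positive definite tensor and $W$ vanishes on a closed curve. We prove that the energy is $O(|\log\varepsilon|)$ and that solutions converge away from finitely many interior points. For the two-constant energy of liquid crystals and a boundary datum of degree $-D<0$, we deduce that minimizers have exactly $D$ vortices of degree $-1$, whatever the ratio of the constants. The proof starts from an integral version of the maximum principle for the phase of Mironescu and Shafrir.

## 1. Statement of the problem

Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain such that $x\cdot n>0$ on $\partial\Omega$. Given $K_1,K_3>0$, consider, for $u:\Omega\to\mathbb R^2$ equal to a smooth map $g:\partial\Omega\to\mathbb S^1$ on the boundary, the energy

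$$\int_\Omega\Big[\frac{K_1}2(\operatorname{div}u)^2+\frac{K_3}2(\operatorname{curl}u)^2+\frac{(1-|u|^2)^2}{4\varepsilon^2}\Big].\tag{1.1}$$

When $K_1=K_3$, this is the Ginzburg–Landau energy up to a constant. Bethuel, Brezis and Hélein [3] described the limit $\varepsilon\to0$ of its minimizers and, in their Chapter X, of all its critical points.

When $K_1\ne K_3$, the available asymptotic results concern minimizers. Colbert-Kelly and Phillips [6] treated positive degrees. For negative degrees, Golovaty, Mironescu and Sternberg [11] obtained the leading order of the energy, and showed that the vortices have degree $-1$ if $K_1/K_3$ is close to $1$. Other estimates for anisotropic minimizers are in [4, 7]. Kowalczyk, Lamy and Smyrnelis [12] point out that the known proof of logarithmic energy growth for non-minimizing solutions depends on isotropy. To our knowledge two questions have remained open: the behavior of critical points, and the vortex structure of minimizers of negative degree for general $K_1/K_3$.

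We treat the first question for the more general energy

$$E_\varepsilon(u)=\int_\Omega e_\varepsilon(u),\qquad e_\varepsilon(u)=\frac12\mathbb A\nabla u:\nabla u+\frac{W(u)}{\varepsilon^2},\qquad u:\Omega\to\mathbb R^m .$$

Its critical points solve

$$\operatorname{div}(\mathbb A\nabla u)=\varepsilon^{-2}\nabla W(u)\ \text{ in }\Omega,\qquad u=g\ \text{ on }\partial\Omega.\tag{1.2}$$

The argument of [3] uses the identity $\operatorname{div}(u\times\nabla u)=0$, which fails here. Mironescu and Shafrir [14] did without it for $\mathbb A=\mathrm{Id}$ and a non-symmetric $W$. They showed that if $\varphi$ is the phase and $t$ the distance to the well, then $\exp k(\pm\varphi+\mu t^2/2)$ is subharmonic for suitable $k$ and $\mu$. That pointwise computation requires a scalar principal part. We use two tools.

1. An integral form of their principle, which survives the coupling (Proposition 2.3). It bounds the energy in terms of the oscillation of the phase, up to the boundary.
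2. A correction of $\nabla\varphi$ which is constant on plane waves and quasiregular in general (Lemma 3.2). It shows that a large phase follows a convex homogenized equation, to which Pohozaev's identity can be applied.

Our assumptions are the following.

- **(H1)** $\mathbb A$ is a constant, symmetric, positive definite operator on $m\times2$ matrices.
- **(H2)** $W:\mathbb R^m\to[0,\infty)$ is smooth, $\Gamma=W^{-1}(0)$ is a smooth simple closed curve, and $W\ge c\operatorname{dist}^2(\cdot,\Gamma)$ near $\Gamma$.
- **(H3)** $|z|^q+|\nabla W(z)|^q\le C(1+W(z))$ for some $q>1$.
- **(H4)** $g:\partial\Omega\to\Gamma$ is smooth.

By (H3), $W$ has polynomial growth, so $H^1$ solutions of (1.2) are smooth in $\overline\Omega$. The energy (1.1) is covered. Indeed, subtracting the null Lagrangian $\min(K_1,K_3)\det\nabla u$ makes its elastic part positive definite and changes the energy by a constant.

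**Theorem 1.1.** *Assume (H1)–(H4), and let $u_\varepsilon$ be any solution of (1.2). For small $\varepsilon$,*

$$E_\varepsilon(u_\varepsilon)\le C|\log\varepsilon|,\qquad \|\nabla u_\varepsilon\|_{L^p(\Omega)}\le C_p\quad(1\le p<2).\tag{1.3}$$

*Every sequence $\varepsilon_n\to0$ has a subsequence for which there are a finite set $\mathcal A=\{a_1,\dots,a_N\}\subset\Omega$ and a map $u_*\in C^\infty(\overline\Omega\setminus\mathcal A;\Gamma)$ such that:*

1. *$u_{\varepsilon_n}\to u_*$ in $W^{1,p}(\Omega)$ for $p<2$, in $C^\infty_{loc}(\Omega\setminus\mathcal A)$, and in $(C^0_{loc}\cap H^1_{loc})(\overline\Omega\setminus\mathcal A)$.*
2. *In $\Omega\setminus\mathcal A$, $u_*$ is a critical point of $\int\mathbb A\nabla u:\nabla u$ among $\Gamma$-valued maps.*
3. *$W(u_{\varepsilon_n})/\varepsilon_n^2\rightharpoonup\sum_jm_j\delta_{a_j}$, with every $m_j>0$.*

For the second question, set

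$$a(w)=K_1\cos^2w+K_3\sin^2w,\qquad J(\lambda)=\int_0^{2\pi}\Big(\sqrt{a(a+\lambda)}-a\Big)\,dw,\qquad c_{-1}=\max_{\lambda\ge0}\,\big(2J(\lambda)-\pi\lambda\big).$$

**Theorem 1.2.** *Let $K_1,K_3>0$ be arbitrary and let $\deg g=-D<0$. The minimum of (1.1) is $Dc_{-1}|\log\varepsilon|+O(1)$. For minimizers, Theorem 1.1 holds with $N=D$, and $u_*$ has degree $-1$ around each $a_j$.*

For general critical points we do not determine the degrees of the $a_j$ or the masses $m_j$. In particular, we do not show that the degrees are nonzero, as they are in [3, 14].

Section 2 introduces coordinates and proves the integral maximum principle. Section 3 deals with solutions that stay close to $\Gamma$. Theorem 1.1 is proved in Section 4, and Theorem 1.2 in Section 5.

## 2. Preliminaries

### 2.1 Coordinates and equations

The normal bundle of $\Gamma$ is orientable, hence trivial. In tubular coordinates $(\varphi,t)$, (H2) gives $W=\frac12Q(\varphi,t)t\cdot t$ with $Q$ smooth and positive definite. Setting $s=Q^{1/2}t$, we obtain a diffeomorphism $\Psi$ from $(\mathbb R/2\pi\mathbb Z)\times\{|s|<2\eta_*\}$ onto a neighborhood of $\Gamma$ such that

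$$W(\Psi(\varphi,s))=\tfrac12|s|^2 .$$

Where $u=\Psi(\varphi,s)$ with $|s|\le\eta_*$, we put $U=(\varphi,s)$. The phase $\varphi$ is defined locally, and $\nabla\varphi$ globally. We have $\mathbb A\nabla u:\nabla u=\mathbb G(U)\nabla U:\nabla U$, with $\mathbb G$ smooth, periodic in $\varphi$ and uniformly positive definite. Thus $e_\varepsilon(u)$ is comparable to $|\nabla U|^2+|s|^2/\varepsilon^2$. For test functions $V=(V^0,V')$, equation (1.2) reads

$$\int\Big[\mathbb G(U)\nabla U:\nabla V+\frac12\big(D\mathbb G(U)V\big)\nabla U:\nabla U+\frac{s\cdot V'}{\varepsilon^2}\Big]=0.\tag{2.1}$$

Let $A(\varphi)$ be the $2\times2$ block of $\mathbb G(\varphi,0)$ acting on $\nabla\varphi$. The Euler–Lagrange equation for $\Gamma$-valued maps is $\mathcal M\varphi=0$, where

$$\mathcal M\varphi=A(\varphi):D^2\varphi+\tfrac12A'(\varphi)\nabla\varphi\cdot\nabla\varphi .$$

Its Hölder continuous $H^1$ solutions with smooth Dirichlet data are smooth up to the boundary [13, Chapter 4].

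**Lemma 2.1.** *Let $u$ solve the system in $B_{1/\Lambda}(x)$, with $|s|\le\eta_*$ and $|\nabla U|\le\Lambda$ there. Then, at $x$ and for all $k\ge0$,*

$$|D^{k+1}U|\le C_k\Lambda^{k+1},\qquad |D^ks|\le C_k\varepsilon^2\Lambda^{k+2},\qquad|\mathcal M\varphi|\le C\varepsilon^2\Lambda^4 .$$

*Proof.* By scaling, take $\Lambda=1$. Test (2.1) with $V=(-1)^k\partial^\alpha(\zeta^2\partial^\alpha U)$, where $|\alpha|=k\ge1$ and $\zeta$ is a cutoff. The singular term equals $\varepsilon^{-2}\int\zeta^2|\partial^\alpha s|^2\ge0$, and we drop it. In the quadratic term, move only $k-1$ derivatives off $V$.

Apart from the principal term, we are left with derivatives of $U$ of order at most $k$, multiplied by $\partial^\alpha U$ or $\zeta\nabla\partial^\alpha U$. Since $|\nabla U|\le1$, Moser's product inequality gives

$$\|\nabla U\|_{H^k(B')}\le C\big(1+\|\nabla U\|_{H^{k-1}(B)}\big)$$

for nested discs $B'\Subset B$, uniformly in $\varepsilon$. This proves the first estimate. The $s$-components of the system express $s/\varepsilon^2$ through $U$, $\nabla U$ and $D^2U$, which proves the second. The $\varphi$-component then gives $|\mathcal M\varphi|\le C(|s|+|\nabla s|+|D^2s|)$. ∎

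The stress tensor $T_{ij}=\partial_iu\cdot(\mathbb A\nabla u)_j-e_\varepsilon(u)\delta_{ij}$ satisfies

$$\sum_j\partial_jT_{ij}=0,\qquad \operatorname{tr}T=-2W(u)/\varepsilon^2,\qquad |T|\le Ce_\varepsilon(u).\tag{2.2}$$

For a $\Gamma$-valued map it reduces to $T_0(\varphi,\nabla\varphi)$, where

$$T_0(\varphi,\xi)=\xi\otimes A(\varphi)\xi-\tfrac12(A(\varphi)\xi\cdot\xi)I,\qquad \det T_0=-\tfrac14(A(\varphi)\xi\cdot\xi)^2 .$$

The next lemma replaces the holomorphy of the Hopf differential.

**Lemma 2.2.** *Let $O\subset\mathbb R^2$ be open and connected. Let $T\in L^2_{loc}(O)$ have divergence-free rows and satisfy $|T|^2\le-C\det T$ a.e. If $T$ vanishes on a nonempty open set, then $T=0$.*

*Proof.* In a disc, the rows of $T$ are $\nabla^\perp\Phi_1$ and $\nabla^\perp\Phi_2$, and $(\Phi_1,-\Phi_2)$ is quasiregular. By Stoilow's theorem [1, §5.5], such a map is a holomorphic function composed with a homeomorphism. It is therefore constant if it is constant on an open set. We conclude by connectedness. ∎

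### 2.2 An integral maximum principle for the phase

The gradient of $\exp K(\pm\varphi+K|s|^2/2)$ with respect to $(\varphi,s)$ is, to leading order, a multiple of $e^{\pm K\varphi}(\pm1,Ks)$. Instead of computing the Laplacian of these two functions as in [14], we use the sum of their gradients as a test function. For scalar equations, exponential test functions go back to [13].

**Proposition 2.3.** *There are $K,\eta_0,C>0$, depending only on $\mathbb A$ and $W$, with the following property. Let $u$ solve (1.2) and let $\zeta\in C_c^\infty(\mathbb R^2)$. Assume that $|s|\le\eta_0$ and that $\varphi$ is single-valued on $\overline\Omega\cap\operatorname{supp}\zeta$. Let $\chi$ be Lipschitz, with $\chi=\varphi$ on $\partial\Omega\cap\operatorname{supp}\zeta$, and put $\psi=\varphi-\chi$. Then*

$$\int_\Omega\zeta^2\cosh(K\psi)\,e_\varepsilon(u)\le C\int_\Omega\cosh(K\psi)\Big[(\psi^2+|s|^2)|\nabla\zeta|^2+\zeta^2|\nabla\chi|^2\Big].\tag{2.3}$$

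*Proof.* Let $K\geq1$ and $h=K^{-1}\sinh(K\psi)$. With primes denoting derivatives in $\psi$,

$$h'=\cosh(K\psi),\qquad |h|\le\min(K^{-1},|\psi|)\,h',\qquad|h''|\le Kh'.$$

The function $V=\zeta^2(h,h's)$ vanishes on $\partial\Omega$, and

$$\nabla V=\zeta^2h'\,\nabla U-\zeta^2h'\,(\nabla\chi,0)+\zeta^2h''\,(0,s\otimes\nabla\psi)+2\zeta\,(h,h's)\otimes\nabla\zeta .$$

Inserting this in (2.1), we get

$$\begin{aligned}\int\zeta^2h'\Big(\mathbb G\nabla U:\nabla U+\frac{|s|^2}{\varepsilon^2}\Big)\le C\int h'\Big[&\zeta^2\big(K^{-1}+K|s|\big)|\nabla U|^2+\zeta^2(1+K|s|)|\nabla\chi||\nabla U|\\&+|\zeta||\nabla\zeta|(|\psi|+|s|)|\nabla U|\Big],\end{aligned}$$

with $C$ independent of $K$. Take $K$ large and $\eta_0=K^{-2}$. The first term on the right is absorbed by the left-hand side, and Young's inequality handles the other two. ∎

## 3. Solutions without vortices

In this section, $C_1$ is a given constant, and the solutions satisfy

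$$|s|+\varepsilon|\nabla u|\le\eta,\qquad \varepsilon^2\int|\nabla u|^4\le C_1\tag{3.1}$$

on the set under consideration. The number $\eta\le\eta_0$ depends on $C_1$ and will be fixed in Proposition 3.3. Both conditions are invariant when $x$ and $\varepsilon$ are rescaled together.

Fix $r_0\le1/2$ so small that $\Omega\cap B_r(x)$ is connected and simply connected for all $x\in\overline\Omega$ and $r\le r_0$.

### 3.1 Bounded phases

**Proposition 3.1.** *There are $\sigma,C>0$ such that the following holds. Let $u$ solve (1.2), let $x_0\in\overline\Omega$ and $r\le r_0$. If (3.1) holds and $\operatorname{osc}\varphi\le1$ in $\Omega\cap B_r(x_0)$, then*

$$\int_{\Omega\cap B_{r/2}(x_0)}e_\varepsilon(u)\le C,\qquad\int_{\Omega\cap B_{r/4}(x_0)}e_\varepsilon(u)^{1+\sigma}\le Cr^{-2\sigma}.$$

*Proof.* If $B_r(x_0)$ meets $\partial\Omega$, let $\chi_0$ be a Lipschitz extension of the boundary values of $\varphi$, with $|\nabla\chi_0|\le C$. Otherwise let $\chi_0=\varphi(x_0)$. The first estimate is (2.3) with $\chi=\chi_0$.

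Extend $e=e_\varepsilon(u)$ and $s$ by zero outside $\Omega$. Take concentric discs $B_\varrho\subset B_{2\varrho}\subset B_r(x_0)$, and write $\langle\cdot\rangle_\varrho$ for the mean over $B_\varrho$. We claim that

$$\langle e\rangle_\varrho\le C\langle e^{1/2}\rangle_{2\varrho}^2+C.\tag{3.2}$$

By the Sobolev–Poincaré inequality,

$$\langle|s|^2\rangle_{2\varrho}\le C\varrho^2\langle|\nabla s|\rangle_{2\varrho}^2+C\langle|s|\rangle_{2\varrho}^2\le C(\varrho^2+\varepsilon^2)\langle e^{1/2}\rangle_{2\varrho}^2.\tag{3.3}$$

Suppose that $\varrho\ge\varepsilon$. Apply (2.3) with a cutoff supported in $B_{3\varrho/2}$. If this disc lies in $\Omega$, let $\chi$ be the mean of $\varphi$ on it. Otherwise let $\chi=\chi_0$; the zero extension of $\psi$ then vanishes on a fixed fraction of $B_{2\varrho}$. In both cases $\psi$ is bounded, and (3.2) follows from (3.3) and the Sobolev–Poincaré inequality for $\psi$.

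Suppose that $\varrho<\varepsilon$. The right-hand side of (1.2) is $O(|s|/\varepsilon^2)$. Caccioppoli's inequality for the linear operator, followed by the Sobolev–Poincaré inequality, gives

$$\langle e\rangle_\varrho\le C\langle e^{1/2}\rangle_{2\varrho}^2+C(\varrho^2\varepsilon^{-4}+\varepsilon^{-2})\langle|s|^2\rangle_{2\varrho}+C .$$

Again (3.3) yields (3.2).

By Gehring's lemma [9, Chapter V], (3.2) implies $\langle e^{1+\sigma}\rangle_{r/4}^{1/(1+\sigma)}\le C\langle e\rangle_{r/2}+C$ for some $\sigma>0$. ∎

In particular, by Morrey's embedding, $u$ satisfies a scale-invariant Hölder bound up to $\partial\Omega$.

### 3.2 Large phases

The constant in (2.3) grows exponentially with the oscillation of the phase, so large phases need a different argument. Set

$$N(\varphi,\xi)=\sqrt{A(\varphi)\xi\cdot\xi},\qquad\bar N(\xi)=\frac1{2\pi}\int_0^{2\pi}N(\varphi,\xi)\,d\varphi,\qquad F=\tfrac12\bar N^2 .$$

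Since $\bar N$ is an average of Euclidean norms, $F$ is even, $2$-homogeneous and smooth away from $0$, with $cI\le D^2F\le CI$. Integrands of this form are known from the homogenization of minimization problems [5]. We define the *corrected gradient*

$$P=\mathcal P(\varphi,\nabla\varphi),\qquad \mathcal P(\varphi,\xi)=\frac{N(\varphi,\xi)}{\bar N(\xi)}\,\xi,\qquad\mathcal P(\varphi,0)=0 .$$

For a one-dimensional solution of $\mathcal M\varphi=0$, $P$ is constant and equals the mean value of $\nabla\varphi$.

**Lemma 3.2.** *There is $\alpha>0$ such that every smooth function $\varphi$ in $B_\ell$ satisfies*

$$\ell^\alpha[P]_{C^\alpha(B_{\ell/2})}+\|\nabla P\|_{L^2(B_{\ell/2})}\le C\big(\|\nabla\varphi\|_\infty+\ell\,\|\mathcal M\varphi\|_\infty\big).$$

*Proof.* The map $P$ is locally Lipschitz, and $\nabla P=0$ a.e. on $\{\nabla\varphi=0\}$. Elsewhere, put $\xi=\nabla\varphi$. By homogeneity, $\partial_\varphi\mathcal P=(\partial_\varphi N/N)\,D_\xi\mathcal P\,\xi$. Hence

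$$\nabla P=D_\xi\mathcal P\;Y,\qquad Y=D^2\varphi+\frac{\partial_\varphi N}N\,\xi\otimes\xi .$$

The matrix $Y$ is symmetric, and $A:Y=\mathcal M\varphi$. Therefore

$$|A^{1/2}YA^{1/2}|^2=(\mathcal M\varphi)^2-2\det A\,\det Y.$$

Moreover, $D_\xi\mathcal P$ is bounded and has determinant $(N/\bar N)^2\ge c$. It follows that

$$|\nabla P|^2\le-C\det\nabla P+C'(\mathcal M\varphi)^2.\tag{3.4}$$

The rest is the classical argument of Morrey and Nirenberg [10, Chapter 12]. Multiplying (3.4) by the square of a cutoff and integrating the Jacobian by parts gives the $L^2$ bound. For $\mathcal D(r)=\int_{B_r(x)}|\nabla P|^2$, Stokes' formula and Wirtinger's inequality give

$$\mathcal D(r)\le Cr\mathcal D'(r)+Cr^2\|\mathcal M\varphi\|_\infty^2.$$

Thus $\mathcal D$ decays like a power of $r$, and Morrey's lemma gives the Hölder bound. ∎

**Proposition 3.3.** *If $\eta$ is small enough, then every solution in $\overline B_1$ with $\varepsilon\le1$ that satisfies (3.1) obeys*

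$$\sup_{B_{1/2}}|\nabla U|\le C\min\Big(1+\operatorname{osc}_{B_1}\varphi,\ \varepsilon^{-1/2}\Big).$$

*In particular, an entire solution satisfying (3.1) in $\mathbb R^2$ is constant.*

*Proof.* Let $\Theta=\max_{\overline B_1}(1-|x|)|\nabla U|$ be attained at $x_0$. We may assume that $\Theta\ge4$. Put $\Lambda=|\nabla U(x_0)|$ and $r=(1-|x_0|)/2$. Then $\Theta=2r\Lambda$, and $|\nabla U|\le2\Lambda$ in $B_r(x_0)$. By Lemma 2.1,

$$|\mathcal M\varphi|\le C\varepsilon^2\Lambda^4,\qquad|\nabla s|\le C\eta^2\Lambda\qquad\text{in }B_{r/2}(x_0).$$

For small $\eta$ we thus have $|P(x_0)|\ge c\Lambda$.

Let $\ell=\min(r/2,\varepsilon^{-2}\Lambda^{-3})$. Lemma 3.2 gives $|P(x)-P(x_0)|\le C\Lambda(|x-x_0|/\ell)^\alpha$ in $B_{\ell/2}(x_0)$. Now $\nabla\varphi$ is a multiple of $P$ by a factor bounded above and below. So, with $\nu=P(x_0)/|P(x_0)|$, we have $\partial_\nu\varphi\ge c\Lambda$ in $B_{c\ell}(x_0)$. Consequently

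$$\Lambda\ell\le C\operatorname{osc}\varphi,\qquad\varepsilon^2\Lambda^4\ell^2\le CC_1 .$$

If $\ell=\varepsilon^{-2}\Lambda^{-3}$, the second inequality says that $(\varepsilon\Lambda)^{-2}\le CC_1$. This is impossible for small $\eta$. Hence $\ell=r/2$, and the two inequalities give $\Theta\le C\operatorname{osc}\varphi$ and $\varepsilon^2\Theta^4\le C$.

For an entire solution with $\varepsilon=1$, the estimate rescaled to $B_R$ reads $\sup_{B_{R/2}}|\nabla U|\le CR^{-1/2}$. Let $R\to\infty$. ∎

From now on $\eta$ is fixed. For $p\in\mathbb R^2$, set

$$\bar T(p)=p\otimes\nabla F(p)-F(p)I .$$

This matrix is traceless, and its determinant is $-F(p)^2$.

**Proposition 3.4.** *Let $u_n$ be solutions in $\overline B_1$ satisfying (3.1), with $\varepsilon_n\to0$. Assume that $|\nabla U_n|\le CH_n$, where $H_n\to\infty$. Then, along a subsequence and in $B_{1/8}$:*

1. *$P_n/H_n$ converges uniformly to some $p\in C^0\cap H^1$.*
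2. *$\nabla\varphi_n/H_n\rightharpoonup p$ and $T_n/H_n^2\rightharpoonup\bar T(p)$, weakly-$*$ in $L^\infty$.*
3. *$\operatorname{curl}p=0$ and $\operatorname{div}\nabla F(p)=0$.*

*Proof.* By Proposition 3.3, we may apply Lemma 2.1 with $\Lambda=C\varepsilon_n^{-1/2}$. In $B_{1/4}$ we obtain

$$|\mathcal M\varphi_n|\le C,\qquad |s_n|\le C\varepsilon_n,\qquad|\nabla s_n|\le C .$$

Hence $T_n=T_0(\varphi_n,\nabla\varphi_n)+o(H_n^2)$ uniformly, and item 1 follows from Lemma 3.2. Inverting $\mathcal P$, we find that

$$\frac{\nabla\varphi_n}{H_n}=\frac{\bar N(p)}{N(\varphi_n,p)}\,p+o(1)\quad\text{uniformly},\tag{3.5}$$

where the first term on the right is $0$ if $p=0$.

Let $(\mu_x)$ be the Young measure of $\varphi_n$ modulo $2\pi$. If $h$ is continuous and periodic with mean zero, then $h(\varphi_n)\nabla\varphi_n/H_n$ is the gradient of a function of size $O(1/H_n)$. So it tends weakly to $0$. By (3.5), at almost every point where $p\neq0$, the measure $\mu_x/N(\cdot,p)$ annihilates all such $h$. Thus

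$$d\mu_x=\frac{N(\varphi,p)}{\bar N(p)}\,\frac{d\varphi}{2\pi}.$$

Averaging (3.5) gives $\nabla\varphi_n/H_n\rightharpoonup p$. Since $A(\varphi)p=N\nabla_\xi N$, we have

$$T_0\Big(\varphi,\frac{\bar N}{N}p\Big)=\frac{\bar N^2}{N}\,p\otimes\nabla_\xi N-F(p)I,$$

and the $\mu_x$-average of this matrix is $\bar T(p)$. This proves item 2.

It follows that $\operatorname{curl}p=0$ and $\operatorname{div}\bar T(p)=0$. As $p\in H^1$ and $\nabla F$ is Lipschitz, these identities give $p\,\operatorname{div}\nabla F(p)=0$ a.e. Finally, the derivatives of $\nabla F(p)$ vanish a.e. on $\{p=0\}$. ∎

The limit equation has the following Liouville property.

**Lemma 3.5.** *Let $Z\subset\mathbb R^2$ be finite and nonempty. Let $v\in C^1(\mathbb R^2\setminus Z)$ satisfy $\operatorname{div}\nabla F(\nabla v)=0$ and $|\nabla v|\le C/\operatorname{dist}(\cdot,Z)$. Assume that for each $z\in Z$ and all small $r$,*

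$$\int_{\partial B_r(z)}(x-z)\cdot\bar T(\nabla v)\nu=0.\tag{3.6}$$

*Then $v$ is constant.*

*Proof.* Let $N^\circ$ be the norm dual to $\bar N$, and let $G=\log N^\circ$. By duality,

$$\nabla F(\nabla G)=\frac{x}{N^\circ(x)^2},\qquad F(\nabla G)=\frac1{2N^\circ(x)^2},\qquad x\cdot\nabla G=1 .$$

The first field is divergence-free away from $0$, with flux $\omega=\int_{\mathbb S^1}(N^\circ)^{-2}>0$. For $c\in\mathbb R$, the integral in (3.6), computed for $cG$ and $z=0$, equals $c^2\omega/2$.

Fix $z\in Z$, say $z=0$. Choose $c$ so that $X=\nabla F(\nabla v)-\nabla F(c\nabla G)$ has zero flux around $0$, and put $w=v-cG$. Integrate $X\cdot\nabla w\ge c'|\nabla w|^2$ over an annulus centered at $0$. On each boundary circle we may subtract from $w$ its mean, because the flux is zero. Each boundary term is then at most

$$Cr\int_{\partial B_r}|\nabla w|^2\le C.$$

Hence $\nabla w\in L^2$ near $0$, and $r\int_{\partial B_r}|\nabla w|^2\to0$ along some sequence $r\to0$. Along this sequence, the integral in (3.6) tends to $c^2\omega/2$. So $c=0$.

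Thus $\nabla F(\nabla v)$ has zero flux around each point of $Z$, and hence also across large circles. The same integration by parts, on $B_R\setminus\bigcup_zB_r(z)$, gives $\nabla v\in L^2(\mathbb R^2)$. We may then choose $r\to0$ and $R\to\infty$ so that all boundary terms tend to $0$. Therefore $\int F(\nabla v)=0$. ∎

## 4. General solutions

In this section $u=u_\varepsilon$ is an arbitrary solution of (1.2), and $\varepsilon$ is small.

### 4.1 Preliminary estimates

The first two lemmas follow [3] and [14]. As in [11, 12], linear elliptic estimates replace the maximum principle for $|u|$.

**Lemma 4.1.** *We have*

$$\int_\Omega\frac{W(u)}{\varepsilon^2}+\int_{\partial\Omega}|\nabla u|^2\le C,\tag{4.1}$$

$$|u|+\varepsilon|\nabla u|+\varepsilon^2|D^2u|\le C,\qquad\varepsilon^2\int_\Omega|\nabla u|^4\le C_1.\tag{4.2}$$

*Proof.* By (2.2), $\int_{\partial\Omega}x\cdot Tn=-2\int_\Omega W(u)/\varepsilon^2$. On $\partial\Omega$,

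$$x\cdot Tn=\tfrac12(x\cdot n)\,\mathbb A(\partial_nu\otimes n):(\partial_nu\otimes n)+O(1+|\partial_nu|).$$

Since $x\cdot n>0$, this gives (4.1).

Rescale by $\varepsilon$. By (4.1) and (H3), $u$ and $\nabla W(u)$ are bounded in $L^q$ on unit discs. Local $W^{2,q}$ estimates, valid up to the boundary, bound $u$ in $L^\infty$. Then $W^{2,p}$ and Schauder estimates give the first part of (4.2).

On bounded sets, $|\nabla W|^2\le CW$. Hence $\|u\|_{H^2}\le C/\varepsilon$ by (4.1). The last bound follows from the inequality $\|\nabla u\|_{L^4}^2\le C\|u\|_{L^\infty}\|u\|_{H^2}$. ∎

We apply Section 3 with this constant $C_1$.

**Lemma 4.2.** *There are $\lambda,c>0$ and sets $S=S_\varepsilon\subset\Omega$ of bounded cardinality such that*

$$\int_{\Omega\cap B_\varepsilon(y)}\frac{W(u)}{\varepsilon^2}\ge c\quad\text{for all }y\in S,\tag{4.3}$$

*and (3.1) holds on $\{d\ge\lambda\varepsilon\}$, where $d(x)=\min(1,\operatorname{dist}(x,S))$.*

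*Proof.* Let $S$ be a maximal $2\varepsilon$-separated subset of $\{\operatorname{dist}(u,\Gamma)>\delta\}$. By (4.2), (4.3) holds with $c=c(\delta)$. By (4.1), $S$ has bounded cardinality.

Put $L=\delta^{-1/2}$ and $\lambda=L+2$. If $d(x)\ge\lambda\varepsilon$, then $\operatorname{dist}(u,\Gamma)\le\delta$ in $\Omega\cap B_{L\varepsilon}(x)$. After rescaling this disc to unit size, $u$ and $\operatorname{div}(\mathbb A\nabla u)$ are bounded independently of $\delta$. Hence $\varepsilon|\nabla u(x)|\le C\sqrt\delta$. It remains to take $\delta$ small. ∎

If $S$ is empty, we take $d\equiv1$.

Below, *rescaling at $(x_n,r_n)$* means passing to $z\mapsto u_{\varepsilon_n}(x_n+r_nz)$. This map solves the system in $\Omega_n=(\Omega-x_n)/r_n$, with parameter $\varepsilon_n/r_n$. We extend its energy density $e_n$ and its stress tensor $T_n$ by zero outside $\Omega_n$. By (2.2) and (4.1),

$$\operatorname{div}T_n\ \text{ is a measure on }\partial\Omega_n\text{ of total mass at most }Cr_n.\tag{4.4}$$

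**Lemma 4.3.** *Rescale at $(x_n,r_n)$, where $r_n\to0$, $\varepsilon_n/r_n\to0$ and $\operatorname{dist}(x_n,\partial\Omega)\le Cr_n$. Let $Z$ be finite. Assume that each point of $\mathbb R^2\setminus Z$ has a neighborhood in which, for large $n$, (3.1) holds and $\operatorname{osc}\varphi_n\le1$. Then $e_n\to0$ in $L^1_{loc}(\mathbb R^2\setminus Z)$.*

*Proof.* Along a subsequence, $\Omega_n$ tends to a half-plane $\mathbb H$. By Proposition 3.1, $e_n$ is bounded in $L^{1+\sigma}_{loc}(\mathbb R^2\setminus Z)$, and the maps are locally uniformly Hölder continuous up to the boundary.

By Proposition 3.3 and Lemma 2.1, a subsequence converges smoothly in $\mathbb H\setminus Z$ to a $\Gamma$-valued map, and the potential term tends to $0$ there. The phase $\varphi_*$ of the limit solves $\mathcal M\varphi_*=0$ and is locally constant on $\partial\mathbb H\setminus Z$. So it is smooth in $\overline{\mathbb H}\setminus Z$.

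By equi-integrability, $T_n\to T_0(\varphi_*,\nabla\varphi_*)\mathbf 1_{\mathbb H}$ in $L^1_{loc}(\mathbb R^2\setminus Z)$. By (4.4), this limit is divergence-free in $\mathbb R^2\setminus Z$. Lemma 2.2 shows that it vanishes. Thus $\nabla\varphi_*=0$, and equi-integrability gives the conclusion. ∎

### 4.2 A scale-invariant bound for the phase

For $x\in\overline\Omega$ with $d(x)\ge2\lambda\varepsilon$, let $\rho(x)$ be the largest $r\le r_0d(x)$ such that $\operatorname{osc}\varphi\le1$ in $\Omega\cap B_r(x)$. Note that (3.1) holds in this set. The central estimate of the paper is the following.

**Proposition 4.4.** *There is $c>0$ such that $\rho(x)\ge c\,d(x)$ whenever $d(x)\ge2\lambda\varepsilon$.*

*Proof.* We use a compactness argument in the spirit of [2]. By (4.2), $\rho\ge c\varepsilon$, so $M=\sup d/\rho$ is finite. Suppose that $M_n\to\infty$ along a sequence of solutions. We pass to subsequences without further mention.

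Choose $x_n$ such that $d_n=d(x_n)$ and $\rho_n=\rho(x_n)$ satisfy $d_n/\rho_n\ge M_n/2$. Then $\rho_n\to0$ and $d_n/\varepsilon_n\to\infty$. Moreover,

$$\operatorname{osc}_{\Omega\cap B_{\rho_n}(x_n)}\varphi=1,\qquad\rho(x)\ge\frac{\rho_n\,d(x)}{2d_n}\quad\text{if }d(x)\ge2\lambda\varepsilon_n.\tag{4.5}$$

We first show that $\rho_n/\varepsilon_n\to\infty$. If not, rescale at $(x_n,\varepsilon_n)$. By (4.2) and (4.5), the maps converge in $C^1_{loc}$ to a nonconstant solution in a plane or a half-plane, which satisfies (3.1).

In the case of a half-plane, the limit equals a point of $\Gamma$ on the boundary, and its gradient vanishes there by (4.1). As in [14], we extend it by this constant and obtain an entire solution. In both cases Proposition 3.3 gives a contradiction.

Let $y_n=\operatorname{dist}(x_n,\partial\Omega)$. We distinguish three cases.

*Case 1: $y_n/\rho_n$ is bounded.* Rescale at $(x_n,\rho_n)$. By (4.5), Lemma 4.3 applies with $Z=\emptyset$. So the energy tends to zero locally. Together with the Hölder bound of Proposition 3.1, this contradicts the first part of (4.5).

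In the remaining cases $y_n/\rho_n\to\infty$. Put

$$\ell_n=\min(y_n,d_n),\qquad H_n=\ell_n/\rho_n\to\infty,$$

and rescale at $(x_n,\ell_n)$. The domains converge to a domain $\Omega_\infty$ containing $0$. Let $Z$ be the set of finite limit points of the rescaled sets $S$. It is finite and does not contain $0$.

On each compact subset of $\mathbb R^2\setminus Z$ we have $d\ge cd_n$. So, by (4.5), the rescaled phase oscillates by at most $1$ in discs of radius $c/H_n$ there. This has two consequences.

- By Proposition 3.1, the mean of $e_n/H_n^2$ over such discs is bounded, including near $\partial\Omega_n$.
- By Proposition 3.3, $|\nabla U_n|\le CH_n$ on compact subsets of $\Omega_\infty\setminus Z$.

Proposition 3.4 therefore provides a limit field $p$ in $\Omega_\infty\setminus Z$. By (4.5), $|\nabla\varphi_n|\ge H_n/2$ at some point of $\overline B_{1/H_n}(0)$. Since $P_n/H_n$ converges uniformly near $0$,

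$$p(0)\ne0.\tag{4.6}$$

*Case 2: $y_n/\ell_n$ is bounded.* Then $\Omega_\infty$ is a half-plane or a dilated copy of $\Omega$. By the first consequence above, $T_n/H_n^2$ does not concentrate at the boundary. It converges in $\mathcal D'(\mathbb R^2\setminus Z)$ to the locally bounded field $\bar T(p)\mathbf 1_{\Omega_\infty}$. This field is divergence-free by (4.4), so it vanishes by Lemma 2.2. This contradicts (4.6).

*Case 3: $y_n/\ell_n\to\infty$.* Then $\ell_n=d_n\to0$, $\Omega_\infty=\mathbb R^2$ and $Z\ne\emptyset$. By (4.5) and Proposition 3.3, $|p|\le C/\operatorname{dist}(\cdot,Z)$.

In the original variables, the boundary of $\{d<\lambda\varepsilon_n\}$ inside $\Omega$ has length $O(\varepsilon_n)$, and $|\nabla\varphi|\le C/\varepsilon_n$ on it. By Stokes' formula, the circulation of $\nabla\varphi_n$ along a small circle centered at $z\in Z$ is bounded. After division by $H_n$, we see that $p$ has zero circulation. Thus $p=\nabla v$ with $v$ single-valued.

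Finally, (2.2) and (4.1) give

$$\Big|\int_{\partial B_r(z)}(x-z)\cdot T_n\nu\Big|\le2\int_\Omega\frac{W(u_{\varepsilon_n})}{\varepsilon_n^2}\le C .$$

Divide by $H_n^2$, integrate against a test function of $r$, and let $n\to\infty$. We obtain (3.6). By Lemma 3.5, $p=0$, which contradicts (4.6). ∎

### 4.3 Energy bounds and convergence

*Proof of Theorem 1.1.* By Propositions 4.4 and 3.1, the energy in $\Omega\cap B_{cd(x)}(x)$ is bounded whenever $d(x)\ge2\lambda\varepsilon$. Each set $\{r\le d\le2r\}$ is covered by a bounded number of such discs. On $\{d\le2\lambda\varepsilon\}$ we use (4.2). Summing over dyadic values of $r$, we get

$$E_\varepsilon(u)\le C|\log\varepsilon|,\qquad\int_\Omega|\nabla u|^p\le C\sum_{j\ge0}2^{-j(2-p)}.$$

This proves (1.3).

Pass to a subsequence along which the points of $S_{\varepsilon_n}$ converge, and let $\mathcal A\subset\overline\Omega$ be the set of their limits. By Proposition 3.1, $e_{\varepsilon_n}(u_{\varepsilon_n})$ is bounded in $L^{1+\sigma}_{loc}(\overline\Omega\setminus\mathcal A)$. By Proposition 3.3 and Lemma 2.1, $u_{\varepsilon_n}$ and $s/\varepsilon_n^2$ are bounded in $C^k_{loc}(\Omega\setminus\mathcal A)$ for every $k$.

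Items 1 and 2 follow from Ascoli's and Vitali's theorems. The limit phase solves $\mathcal M\varphi_*=0$, so $u_*$ is smooth in $\overline\Omega\setminus\mathcal A$. The same bounds show that the potential energy concentrates on $\mathcal A$. With (4.3), this gives item 3.

It remains to show that $\mathcal A\subset\Omega$. Suppose that $a\in\mathcal A\cap\partial\Omega$. Choose $r_n\to0$ so slowly that $\varepsilon_n=o(r_n)$ and that the points of $S_{\varepsilon_n}$ converging to $a$ lie within $o(r_n)$ of $a$. By Proposition 4.4, Lemma 4.3 applies at $(a,r_n)$ with $Z=\{0\}$.

Test (2.2) with $(x-a)\,\zeta((x-a)/r_n)$, where $0\le\zeta\le1$, $\zeta=1$ in $B_1$ and $\operatorname{supp}\zeta\subset B_2$. We find

$$\int_{\Omega\cap B_{r_n}(a)}\frac{W(u_{\varepsilon_n})}{\varepsilon_n^2}\le C\int_{B_2\setminus B_1}e_n+Cr_n\int_{\partial\Omega}|\nabla u_{\varepsilon_n}|^2\longrightarrow0 .$$

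This contradicts (4.3). ∎

## 5. Minimizers of the two-constant energy

We now prove Theorem 1.2. Let $E_\varepsilon$ be the positive definite form of (1.1), and write $u=|u|e^{i\varphi}$. The energy density of $e^{i\varphi}$ is $e_0=\frac12A(\varphi)\nabla\varphi\cdot\nabla\varphi$. In polar coordinates about any point, with $t=\log r$ and $w=\varphi-\theta$,

$$r^2e_0=\frac{K_1}2(\cos w\,\varphi_\theta-\sin w\,\varphi_t)^2+\frac{K_3}2(\sin w\,\varphi_\theta+\cos w\,\varphi_t)^2.\tag{5.1}$$

For real $k\le0$, set

$$c_k=\max_{\lambda\ge0}\big((1-k)J(\lambda)-\pi\lambda\big).$$

We have $J(0)=0$ and $J'(0)=\pi$, and $J'$ decreases strictly to $0$. So the maximum is attained at the unique $\lambda_k$ with $(1-k)J'(\lambda_k)=\pi$. The derivative of $c_k$ in $k$ is $-J(\lambda_k)$. Hence $c_k$ is strictly convex in $k\le0$, with $c_0=0$ and $c_{-1}>0$.

For integers $k\ge1$, set $c_k=\pi\min(K_1,K_3)k^2$. Then, for all $k\in\mathbb Z$,

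$$c_k\ge-k\,c_{-1},\quad\text{with equality only if }k\in\{0,-1\}.\tag{5.2}$$

**Lemma 5.1.** *If $e^{i\varphi}$ has degree $k$ in the annulus $B_R\setminus B_r$, then*

$$\int_{B_R\setminus B_r}e_0\ge c_k\log(R/r)-C(k).$$

*There is a $0$-homogeneous map of degree $-1$ whose energy in every such annulus is exactly $c_{-1}\log(R/r)$.*

*Proof.* For $k\ge0$ this is the usual isotropic bound. For $k\le-1$ we use a calibration, as in the Weierstrass theory of extremal fields. Put

$$q(w)=\sqrt{1+\lambda_k/a(w)},\qquad b(w)=(K_3-K_1)\sin w\cos w .$$

The right-hand side of (5.1) is convex in $(\varphi_t,\varphi_\theta)$. It therefore lies above its tangent plane at $(0,1-q(w))$:

$$r^2e_0\ge\tfrac12a(1-q)^2+a(1-q)(\varphi_\theta-1+q)+b(1-q)\varphi_t .$$

Since $\varphi_\theta=1+w_\theta$, $\varphi_t=w_t$ and $a(1-q^2)=-\lambda_k$, this reads

$$r^2e_0\ge-\frac{\lambda_k}2+a(1-q)\,w_\theta+b(1-q)\,w_t.\tag{5.3}$$

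On each circle, $w$ increases by $2\pi(k-1)$. So the first two terms have $\theta$-integral $-\pi\lambda_k+(1-k)J(\lambda_k)=c_k$. The function $b(1-q)$ is odd and periodic, so it has a bounded periodic primitive. The last term of (5.3) thus contributes only bounded boundary terms.

Equality holds in (5.3) if $w_t=0$ and $w_\theta=-q(w)$. Because $2J'(\lambda_k)=\int_0^{2\pi}dw/q$, the relation $(1-k)J'(\lambda_k)=\pi$ says that this solution closes up with degree $k$. ∎

**Remark 5.2.** Homogeneous solutions in annuli are also studied in [8], from which we use nothing. As we recall it, that paper asserts that they can fail to be minimizing in thick annuli. For negative degrees, (5.3) leads to the opposite conclusion, so we have given its derivation in full.

*Proof of Theorem 1.2.* Place the homogeneous map of Lemma 5.1 in $D$ disjoint discs, and multiply it by $\min(1,r/\varepsilon)$. Extend it to $\Omega$ by a fixed $\mathbb S^1$-valued map with boundary value $g$. This gives

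$$\min E_\varepsilon\le Dc_{-1}|\log\varepsilon|+C.\tag{5.4}$$

For the lower bound, it suffices to argue along subsequences of minimizers. By Theorem 1.1, the sets $S$ stay away from $\partial\Omega$. We may assume that there are scales

$$\varepsilon=\sigma_0\ll\sigma_1\ll\dots\ll\sigma_L=1$$

such that each distance between two points of $S$ is comparable to some $\sigma_l$.

For $l<L$, group together the points of $S$ at mutual distance $O(\sigma_l)$, and select one point $x_{l,i}$ in each group. For a large constant $B$, the annuli

$$\mathcal R_{l,i}=\{B\sigma_l<|x-x_{l,i}|<\sigma_{l+1}/B\}$$

are pairwise disjoint and contained in $\Omega$. The degrees $k_{l,i}$ of $u$ on them are bounded, and $\sum_ik_{l,i}=-D$ for each $l$.

In these annuli, Propositions 4.4 and 3.3 give $|\nabla U|\le C/d$. Lemma 2.1 then gives $|s|+d|\nabla s|\le C\varepsilon^2/d^2$. Hence $e_\varepsilon(u)\ge e_0-C\varepsilon^2/d^4$, and the last term has bounded integral. By Lemma 5.1 and (5.2),

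$$E_\varepsilon(u)\ge\sum_{l,i}c_{k_{l,i}}\log\frac{\sigma_{l+1}}{\sigma_l}-C\ge Dc_{-1}|\log\varepsilon|-C.$$

Together with (5.4), this proves the energy expansion. It also shows that every $k_{l,i}$ is $0$ or $-1$, and that the energy in each annulus of degree $0$ is bounded.

The groups of level $L-1$ correspond to the points $a_j$. If some $a_j$ had degree $0$, Fatou's lemma would give $\nabla u_*\in L^2$ near $a_j$. On the other hand, (2.2) and Theorem 1.1 give

$$2m_j\le Cr\int_{\partial B_r(a_j)}|\nabla u_*|^2\quad\text{for all small }r.$$

This would force $m_j=0$, a contradiction. So every $a_j$ has degree $-1$, and $N=D$. ∎
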